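\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sol}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Every Stokes layer is unstable at the inviscid rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the boundary layer above an oscillating flat wall is linearly unstable at every sufficiently large Reynolds number $R$. The growth rate is comparable to $R$, the largest order the energy inequality allows. This holds for the classical sinusoidal Stokes layer, for every other nonconstant smooth periodic wall velocity, and for finite sums of incommensurate harmonics. We deduce an instability of sinusoidal Womersley flow in a circular pipe.
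\end{abstract}

\section{Introduction}

A Stokes layer is the shear flow that forms in a viscous fluid above a flat wall sliding back and forth in its own plane. It was found by Stokes~\cite{Sto51} and has become the standard model of an unsteady boundary layer, describing for instance the flow at the sea bed under a wave or at the wall of a large artery. In experiments it becomes turbulent once the oscillation is strong enough.

Whether this flow is linearly unstable has been studied since the 1970s. The evidence comes from computation and from formal asymptotics, and the two have not agreed. Computations find growing modes above a critical Reynolds number~\cite{BB02}, while the inviscid analysis meant to describe large Reynolds numbers did not produce any~\cite{Hal03}. We prove that the layer is unstable at all large Reynolds numbers, that the growth takes place on the inviscid time scale, and that neither fact depends on the waveform. Subsection~\ref{sub:background} reviews the earlier work. We begin with the definitions.

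\begin{definition}
A \emph{wall motion} is a nonzero real function $f(t)=\sum_{\omega\ne0}f_\omega e^{i\omega t}$ which is either smooth and periodic, or a finite sum with arbitrary real frequencies. Its \emph{Stokes layer} is
\[
U(t,y):=\sum_{\omega\neq 0} f_\omega e^{i\omega t-\sqrt{i\omega}\,y},\qquad y\ge0,\quad \Re\sqrt{i\omega}>0 .
\]
\end{definition}

We use coordinates $(x_1,y,x_3)$ and write a prime for $\partial_y$. For each $R>0$, the field $RU\mathrm e_1$ solves the unforced Navier--Stokes equations with unit viscosity in $\{y>0\}$, with wall velocity $Rf(t)\mathrm e_1$. We call $R$ the Reynolds number. By Galilean invariance, nothing is lost by taking $f$ to have mean zero. The classical case is
\[
f(t)=\cos t,\qquad U(t,y)=e^{-y/\sqrt2}\cos\big(t-y/\sqrt2\big).
\]

\begin{definition}
For $\xi=(\xi_1,\xi_3)\in\R^2\setminus\{0\}$, let
\[
X_\xi:=\{v\in L^2(\R_+;\C^3): i\xi_1v_1+v_2'+i\xi_3v_3=0,\ v_2(0)=0\}.
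\]
A perturbation $v(t,y)e^{i(\xi_1x_1+\xi_3x_3)}$ with $v(t)\in X_\xi$ solves the linearized Navier--Stokes equations if
\begin{equation}\label{eq.lns}
\partial_tv-(\partial_y^2-|\xi|^2)v+i\xi_1RUv+RU'v_2\,\mathrm e_1+(i\xi_1q,\,q',\,i\xi_3q)=0,\qquad v(t,0)=0 .
\end{equation}
We write $\sol^{R,\xi}_{s,t}:X_\xi\to X_\xi$ for the solution operator, and define the \emph{growth rates}
\[
\gamma(R,\xi):=\limsup_{t\to\infty}\frac1t\log\|\sol^{R,\xi}_{0,t}\|,\qquad \gamma(R):=\sup_{\xi\neq0}\gamma(R,\xi).
\]
\end{definition}

The layer is linearly unstable when $\gamma(R)>0$. The energy inequality gives $\gamma(R)\le\frac12R\|U'\|_{L^\infty}$. Our main result says that this order of growth is always attained.

\begin{theorem}\label{thm.main}
For every wall motion $f$ there are $R_0,C>0$ such that
\[
C^{-1}R\le\gamma(R)\le CR\qquad\text{for all }R\ge R_0 .
\]
More precisely, for each $R\ge R_0$ there is a wave vector $\xi$ with $\xi_1\ne0$, $C^{-1}\le|\xi|\le C$ and $\gamma(R,\xi)\ge C^{-1}R$. If $f$ is periodic, then for this $\xi$ equation~\eqref{eq.lns} has a nonzero Floquet solution $e^{\lambda t}\tilde v(t,y)$, where $\tilde v$ has the period of $f$ and $\Re\lambda\ge C^{-1}R$.
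\end{theorem}

The constant $R_0$ is not explicit, and the growing wave may be oblique. For two-dimensional perturbations ($\xi_3=0$), the proof gives the same growth at some Reynolds number in every interval $[C^{-1}R,R]$ with $R\geq R_0$. Nonlinear instability follows from a standard principle.

\begin{corollary}\label{cor.nonlinear}
Let $f$ be periodic and $R\ge R_0$. For suitable periods in $x_1$ and $x_3$, the solution $RU\mathrm e_1$ of the Navier--Stokes equations is Lyapunov unstable in $H^1$.
\end{corollary}

Stokes layers also appear at the wall of a pulsating pipe. In a circular pipe of radius one, with viscosity $\nu$, the pressure gradient $-\partial_1p=4\nu u_0+\ep\Omega\sin\Omega t$ drives the axial flow of Womersley~\cite{Wom55},
\begin{equation}\label{eq.womersley}
u_0(1-r^2)+\ep\Re\bigg[e^{i\Omega t}\bigg(\frac{I_0(\sqrt{i\Omega/\nu}\,r)}{I_0(\sqrt{i\Omega/\nu})}-1\bigg)\bigg],
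\end{equation}
where $I_0$ is the modified Bessel function.

\begin{theorem}\label{thm.pipe}
Let $R_0,C$ be the constants of Theorem~\ref{thm.main} for $f=\cos t$, and let $R\ge R_0$. There is $\Omega_0(R)$ with the following property. If $\Omega\ge\Omega_0$, $\nu\in(0,1]$, $u_0\in[0,1]$ and $\ep=R\sqrt{\nu\Omega}$, then the no-slip Navier--Stokes equations linearized at~\eqref{eq.womersley} have a Floquet solution, periodic along the pipe, with growth rate at least $R\Omega/(2C)$.
\end{theorem}

The case $u_0=0$ is purely oscillatory pipe flow. The case $u_0=1$ shows that a single harmonic, of fixed frequency and amplitude $O(\sqrt\nu)$, destabilizes Hagen--Poiseuille flow.

\subsection{Background}\label{sub:background}

Von Kerczek and Davis~\cite{vKD74} computed Floquet exponents for the classical layer, truncated by a second wall. They found only decay, and suggested that the flow might be stable at every Reynolds number. Hall~\cite{Hal78} treated the half-space and also found stability in the range he could reach; see~\cite{Dav76} for a review of the early work. Blennerhassett and Bassom~\cite{BB02} first found a growing mode numerically, at $R/\sqrt2\approx708$. The computations were later extended to channels and pipes~\cite{BB06,TBBD11}. The threshold is very sensitive to the waveform: a high harmonic of relative size $1\%$ can lower it by as much as $60\%$~\cite{TBBD15}. Recent accounts can be found in~\cite{Zha25,LK26}. We know of no published proof that the classical layer is unstable at even one Reynolds number.

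For large $R$ it is natural to freeze time and solve Rayleigh's equation for each profile $U(t,\cdot)$. Cowley~\cite{Cow87} studied the resulting inviscid modes, which grow during part of the cycle. This does not decide the Floquet problem, since a mode that has grown may later be damped or merge into the continuous spectrum. Hall's analysis of the inviscid problem over a whole period~\cite{Hal03} yielded no growing Floquet mode. Luo and Wu~\cite{LW10} compared instantaneous modes and Floquet modes numerically.

The same obstacle limits the rigorous methods. The constructions of Grenier~\cite{Gre00} and of Grenier, Guo and Nguyen~\cite{GGN16} concern a steady profile, or times over which the profile hardly changes. Here a gain of $e^{cR}$ during one part of the cycle can be cancelled by a loss of the same order during another. A direct proof would need lower bounds on the amplitude passed from each mode to the next, and these amplitudes may be exponentially small.

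\subsection{Overview of the argument}

We avoid following any mode of the physical problem. Squire's transformation~\cite{Squ33} and the change of unknown behind Ukai's formula~\cite{Uka87} reduce~\eqref{eq.lns} to a scalar equation
\[
\partial_tw=\partial_y^2w+aL_k(U(t))w,\qquad a=-i\xi_1R,\quad k=|\xi| .
\]
Here $L_k(V)$ is multiplication by $V$ plus a compact operator. The equation makes sense for all complex $a$ and all small complex $k$. Let $m(t)=\max_yU(t,y)$. We estimate the growth in two unphysical regimes, both with $|a|$ large.

At $k=0$, the spectrum of $L_k(V)$ is the closure of the range of $V$. So for very small $k$ and $\Re a\ge0$, solutions grow at most slightly faster than $\exp(\Re a\int m\,dt)$.

At a \emph{negative} wavenumber $k=-\kappa$, one real eigenvalue sits to the right of the rest of the spectrum at every time. For $a>0$, a solution can therefore follow it indefinitely. The eigenvalue is located by a dispersion relation containing $\int(c-U)^{-2}\,dy$, as in the classical long-wave theory~\cite{DH62,RS64}. When the maximum of $U(t,\cdot)$ is not at the wall, the eigenvalue exceeds $m(t)$ by at least a multiple of $\kappa^{2/3}$. (Interior critical points also drive the instability of the Prandtl equation in~\cite{GVD10}.)

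The two regimes are joined by the complex curve $k=-\mathrm{const}/a^2$, $\Re a\ge0$. On this curve $k$ is negative when $a$ is real, and positive when $a$ is imaginary. Thus both edges of the curve are physical. The logarithm of the norm of the solution operator is subharmonic along the curve. If there were no growth on the edges, the Phragm\'en--Lindel\"of principle would bound the excess growth rate at $k=-\kappa$ by a multiple of $a\kappa$. This is impossible, because $\kappa^{2/3}\gg\kappa$. Quantitatively, we get a lower bound for the growth rate \emph{averaged} over physical wave vectors, and then choose a wave vector that does at least as well as the average.

Bounding Lyapunov exponents from below by subharmonicity is Herman's method~\cite{Her83}, and complexifying until one direction dominates is central to~\cite{Avi15}. Selecting a growing member of a family from an average, with diffusion treated perturbatively on short time blocks, is the technique of~\cite{Row25} for the induction equation. Our treatment of the blocks splits off a compact part, as in~\cite{SF08}.

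\section{Proof of Theorem~\ref{thm.main}}

We first record the only properties of $U$ that we need. Theorem~\ref{thm.main} holds for any shear profile that has them.

\begin{lemma}\label{lem.profile}
There are $B,\beta,m_0>0$ such that:
\begin{enumerate}
\item $|U|+|U'|+|U''|+|\partial_tU|+|\partial_tU'|\le Be^{-\beta y}$;
\item $m(t):=\max_{y\ge0}U(t,y)\ge m_0$ for all $t$;
\item the set $\{t\ge0:U(t,0)<m(t)\}$ has positive lower density.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_1$ be the least positive frequency with $f_{\omega_1}\neq0$, and let $\beta=\sqrt{\omega_1/2}$. The first item follows by differentiating term by term. As $y\to\infty$, uniformly in $t$,
\[
U(t,y)=2|f_{\omega_1}|e^{-\beta y}\big(\cos(\omega_1t-\beta y+\arg f_{\omega_1})+o(1)\big).
\]
The cosine equals $1$ somewhere in every $y$-interval of length $2\pi/\beta$, which gives the second item. The averages of $f$ over $[0,T]$ tend to zero, and those of $f^2$ have a positive limit. Since
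\[
2\|f\|_{L^\infty}\mathbf 1_{\{f\le0\}}\ge|f|-f\ge f^2/\|f\|_{L^\infty}-f,
\]
the set $\{f\le0\}$ has positive lower density. On this set $U(t,0)\le0<m(t)$.
\end{proof}

\begin{definition}
Let $\V$ be the set of real $V\in C^1([0,\infty))$ such that $|V|+|V'|\le Be^{-\beta y}$, $V'$ is $B$-Lipschitz, and $m(V):=\max V\ge m_0$. Let $k_0:=\beta/16$. For $V\in\V$ and $k\in\C$ with $|k|\le2k_0$, define
\begin{align*}
J_kw(y)&:=\int_0^ye^{-k(y-z)}w(z)\,dz,\\
K_k(V)w(y)&:=-V'(y)J_kw(y)+2k\int_y^\infty e^{-k(z-y)}V'(z)J_kw(z)\,dz,\\
L_k(V)w&:=Vw+K_k(V)w .
\end{align*}
\end{definition}

We give $\V$ the norm $\|V\|_*:=\sup_y e^{\beta y/2}(|V|+|V'|)$. By Arzel\`a--Ascoli, $\V$ is compact. By Lemma~\ref{lem.profile}, $t\mapsto U(t)$ is a Lipschitz curve in $\V$. The integral kernel of $K_k(V)$ is
\[
-V'(y)e^{-k(y-z)}\mathbf 1_{\{z<y\}}+2k\int_{\max(y,z)}^\infty e^{-k(2s-y-z)}V'(s)\,ds ,
\]
and its modulus is at most $2\|V\|_*e^{-\beta\max(y,z)/4}$. Hence $K_k(V)$ is a Hilbert--Schmidt operator on $L^2(\R_+)$, holomorphic in $k$ and Lipschitz in $V$. By the analytic Fredholm theorem, the spectrum of $L_k(V)$ outside $[-B,m(V)]$ consists of isolated eigenvalues of finite algebraic multiplicity. We fix $C_0\ge B$ such that $\|V\|_{L^\infty}+\|K_k(V)\|\le C_0$ for all $V$ and $k$ as above.

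\begin{definition}
For $a\in\C$ and $|k|<2k_0$, let $S^{a,k}_{s,t}$ be the solution operator on $L^2(\R_+)$ of
\begin{equation}\label{eq.scalar}
\partial_tw=\partial_y^2w+aL_k(U(t))w,\qquad w(t,0)=0 .
\end{equation}
\end{definition}

The Dyson series around the Dirichlet heat semigroup shows that $S^{a,k}_{s,t}$ is holomorphic in $(a,k)$ and that
\begin{equation}\label{eq.crude}
\|S^{a,k}_{s,t}\|\le e^{C_0|a|(t-s)} .
\end{equation}
The theorem rests on three propositions. The first connects~\eqref{eq.scalar} with the fluid equations.

\begin{proposition}\label{prop.reduction}
Let $k=|\xi|\in(0,k_0]$ and $a=-i\xi_1R$. Then
\[
\|\sol^{R,\xi}_{0,t}\|\ge e^{-k^2t}\|S^{a,k}_{0,t}\| .
\]
Moreover, $\sol^{R,\xi}_{0,t}$ is the sum of a contraction and a compact operator.
\end{proposition}

The second bounds the growth of very long waves.

\begin{proposition}\label{prop.upper}
For every $\eta>0$ there are $k_1\in(0,k_0]$ and $A_1>0$ such that, whenever $|k|\le k_1$, $\Re a\ge0$, $|a|\ge A_1$ and $T\ge1$,
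\[
\log\|S^{a,k}_{0,T}\|\le\Re a\int_0^Tm(t)\,dt+\eta|a|T .
\]
\end{proposition}

The third gives the excess growth at negative wavenumbers.

\begin{proposition}\label{prop.lower}
There are $\kappa_0\in(0,k_0]$, $b>0$ and $T_0\ge1$ with the following property. For every $\kappa\in(0,\kappa_0]$ there is $A_2>0$ such that, for real $a\ge A_2$ and $T\ge T_0$,
\[
\log\|S^{a,-\kappa}_{0,T}\|\ge a\int_0^Tm(t)\,dt+b\kappa^{2/3}aT .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
We first choose constants that do not depend on $R$. Take $\rho>1$ so large that
\[
\kappa:=k_0\rho^{-2}\le\kappa_0\qquad\text{and}\qquad \frac{2C_0}{\rho}\le\delta:=\tfrac13bk_0^{2/3}\rho^{-1/3}.
\]
Let $\eta:=\delta/(2\rho)$, take $k_1$ from Proposition~\ref{prop.upper}, and choose $\Lambda>\rho$ with $k_0\Lambda^{-2}\le k_1$. Set
\[
A:=k_0\Lambda^{-3}R,
\]
and let $R$ be large enough that $A\ge\max(A_1,A_2)$.

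For $T\ge T_0$, define
\[
h_T(\zeta):=\frac1{AT}\log\big\|S^{A\zeta,\,-k_0\zeta^{-2}}_{0,T}\big\|-\frac{\Re\zeta}{T}\int_0^Tm(t)\,dt .
\]
The logarithm of the norm of a holomorphic operator-valued function is subharmonic. So $h_T$ is subharmonic near the closure of the half-annulus
\[
\mathcal O:=\{\zeta:\Re\zeta>0,\ 1<|\zeta|<\Lambda\}.
\]
On the inner arc $h_T\le C_0$, by~\eqref{eq.crude}. On the outer arc $h_T\le\eta\Lambda$, by Proposition~\ref{prop.upper}. At the point $\rho$, Proposition~\ref{prop.lower} gives $h_T(\rho)\ge b\kappa^{2/3}\rho=3\delta$.

Let $\varpi$ be the harmonic measure of $\mathcal O$ at $\rho$. The angle subtended at $\zeta$ by the segment $[-i,i]$ is a positive harmonic function in $\mathcal O$, equal to $\pi/2$ on the inner arc. Hence the inner arc has measure at most $\frac4\pi\arctan(1/\rho)\le2/\rho$. By the inversion $\zeta\mapsto\Lambda/\zeta$, the outer arc has measure at most $2\rho/\Lambda$. The rest of the boundary is $\Sigma:=\{is:s\in\R,\ 1\le|s|\le\Lambda\}$. Subharmonicity gives
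\[
3\delta\le h_T(\rho)\le\frac{2C_0}\rho+2\eta\rho+\int_\Sigma h_T\,d\varpi\le2\delta+\int_\Sigma h_T\,d\varpi .
\]
Since $h_T\le C_0\Lambda$, we may apply Fatou's lemma along integer $T$ to get $\int_\Sigma\limsup_Th_T\,d\varpi\ge\delta$. As $\varpi(\Sigma)\le1$, there is a point $is\in\Sigma$ with
\begin{equation}\label{eq.good-point}
\limsup_{T\to\infty}\frac1T\log\big\|S^{iAs,\,k_0s^{-2}}_{0,T}\big\|\ge\delta A .
\end{equation}

Let $k:=k_0s^{-2}$ and $\xi_1:=-As/R$, so that $-i\xi_1R=iAs$. Then $0<|\xi_1|=k_0|s|\Lambda^{-3}\le k$, and we can choose $\xi_3$ with $|\xi|=k$. Proposition~\ref{prop.reduction} and~\eqref{eq.good-point} give
\[
\gamma(R,\xi)\ge\delta k_0\Lambda^{-3}R-k_0^2,\qquad k_0\Lambda^{-2}\le|\xi|\le k_0 .
\]
This proves the lower bound for large $R$. The same pair $(a,k)$ arises from one of the wave vectors $(\pm k,0)$ at the Reynolds number $R|s|^3\Lambda^{-3}\in[\Lambda^{-3}R,R]$. This proves the remark on two-dimensional perturbations.

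Finally, suppose $f$ has period $P$. The spectral radius of $\sol^{R,\xi}_{0,P}$ is $e^{P\gamma(R,\xi)}>1$. By Proposition~\ref{prop.reduction}, its spectrum outside the closed unit disc consists of isolated eigenvalues. An eigenvector whose eigenvalue has maximal modulus gives the Floquet solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.nonlinear}]
We use~\cite[Theorem 5.1.5]{Hen81}: if a continuous map on a neighborhood of $0$ in a Banach space has the form $v\mapsto Mv+O(\|v\|^p)$, with $p>1$ and $M$ of spectral radius greater than $1$, then $0$ is unstable under iteration. Choose horizontal periods for which $\xi$ is a Fourier mode. By the usual local theory, the period map for perturbations is defined near $0$ in the space of divergence-free $H^1_0$ fields, and it differs from its linearization by $O(\|v\|_{H^1}^2)$. By Theorem~\ref{thm.main}, the linearization has an eigenvalue outside the unit disc.
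\end{proof}

\section{Proof of Proposition~\ref{prop.reduction}}

The change of unknown below removes the irrotational tail $e^{-ky}$ of the perturbation. This is why the resulting equation can be continued to $\Re k<0$.

\begin{proof}[Proof of Proposition~\ref{prop.reduction}]
For $v\in X_\xi$, let
\[
v_\parallel:=\frac{\xi_1v_1+\xi_3v_3}{k},\qquad\psi:=\frac{iv_2}{k},\qquad w:=v_\parallel+iv_2 .
\]
The divergence condition says that $v_\parallel=\psi'$. So $\psi\in H^1_0(\R_+)$, $w=\psi'+k\psi$ and $\psi=J_kw$. Integrating by parts,
\[
\|w\|^2=\|\psi'\|^2+k^2\|\psi\|^2=\|v_\parallel\|^2+\|v_2\|^2\le\|v\|^2 .
\]
Every $w\in L^2$ arises from some $v\in X_\xi$ with $\|v\|=\|w\|$: take $\psi=J_kw$ and $(v_1,v_3)=\psi'\xi/k$.

It therefore suffices to show that $e^{k^2t}w$ solves~\eqref{eq.scalar} whenever $v$ solves~\eqref{eq.lns}. By density we may assume that $v$ is a strong solution, so that $q(t)\in H^1$. Combining the components of~\eqref{eq.lns} gives
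\[
\partial_tw-(\partial_y^2-k^2)w-aUw+aU'\psi+i(q'+kq)=0,\qquad w(t,0)=0 .
\]
Taking the divergence of~\eqref{eq.lns} gives $(\partial_y-k)(q'+kq)=-2ikaU'\psi$. Since $q'+kq\in L^2$, it follows that
\[
q'+kq=2ika\int_y^\infty e^{-k(z-y)}U'\psi\,dz .
\]
Therefore $\partial_tw=(\partial_y^2-k^2)w+aL_k(U(t))w$, as required.

For the last assertion, note that~\eqref{eq.lns} without the term $RU'v_2\mathrm e_1$ generates contractions. The map $v\mapsto U'v_2\mathrm e_1$ is compact from $X_\xi$ to $L^2$, because $\|v_2'\|\le k\|v\|$ and $U'$ decays. Both evolutions are bounded perturbations of the analytic Stokes semigroup. Duhamel's formula thus writes their difference as the integral over $(0,t)$ of a bounded, norm continuous family of compact operators.
\end{proof}

\section{Proof of Proposition~\ref{prop.upper}}

We compare~\eqref{eq.scalar} with the frozen inviscid equation on blocks of length $\tau/|a|$. The error is not small in operator norm, but it is no larger than the growth caused by multiplication by $U$ alone.

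\begin{lemma}\label{lem.block}
Let $\tau>0$. For all sufficiently large $A$, and all $|\theta|\le\pi/2$, $|k|\le k_0$ and $t\ge0$,
\[
\Big\|S^{Ae^{i\theta},k}_{t,t+\tau/A}-\exp\big(\tau e^{i\theta}L_k(U(t))\big)\Big\|\le3e^{\tau m(t)\cos\theta}.
\]
\end{lemma}

\begin{proof}
Let $D$ be $\partial_y^2$ with the Dirichlet condition. For $\nu\ge0$ and $V\in\V$, put
\[
G_\nu(s):=\exp\big(s(\nu D+e^{i\theta}L_k(V))\big),\qquad E_\nu(s):=\exp\big(s(\nu D+e^{i\theta}V)\big).
\]
The energy estimate gives $\|E_\nu(s)\|\le e^{sm(V)\cos\theta}$. The map $t\mapsto L_k(U(t))$ is Lipschitz. So by Duhamel's formula, $S^{Ae^{i\theta},k}_{t,t+\tau/A}$ differs from $G_{1/A}(\tau)$, taken at $V=U(t)$, by at most $C(\tau)/A$. Since $e^{\tau m(t)\cos\theta}\ge1$, it suffices to prove that
\begin{equation}\label{eq.compact-part}
\big\|\big(G_\nu(\tau)-E_\nu(\tau)\big)-\big(G_0(\tau)-E_0(\tau)\big)\big\|\to0\qquad\text{as }\nu\to0,
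\end{equation}
uniformly in $(V,\theta,k)$. These parameters range over a compact set, and all four operators are Lipschitz in them, uniformly in $\nu$. So we may fix the parameters.

With $K=e^{i\theta}K_k(V)$, the Dyson series reads
\[
G_\nu(\tau)-E_\nu(\tau)=\sum_{n\ge1}\int_{0<s_1<\dots<s_n<\tau}E_\nu(\tau-s_n)KE_\nu(s_n-s_{n-1})\cdots KE_\nu(s_1)\,ds .
\]
Since $e^{s\nu D}\to I$ strongly, $E_\nu(s)$ and its adjoint converge strongly to $E_0(s)$ and its adjoint. As $K$ is compact, $E_\nu(s)K$ and $KE_\nu(s)$ converge in norm. Every factor $E_\nu$ in the series stands next to a factor $K$, so each integrand converges in norm. Dominated convergence gives~\eqref{eq.compact-part}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.upper}]
Suppose that $L_0(V)w=cw$ with $c\notin[-B,m(V)]$. Then $\psi=J_0w$ satisfies $(V-c)\psi'=V'\psi$ and $\psi(0)=0$, so $w=0$. Thus the spectrum of $L_0(V)$ lies in $[-B,m(V)]$.

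By compactness of $\V$, the resolvent is bounded, uniformly in $V$, on the curve at distance $\eta$ from this interval. Integrating over that curve gives
\[
\|\exp(\tau e^{i\theta}L_0(V))\|\le C_\eta e^{\tau(m(V)\cos\theta+\eta)}\qquad\text{for }\tau\ge0,\ |\theta|\le\pi/2 .
\]
Fix $\tau$ with $C_\eta+4\le e^{\eta\tau}$. Then choose $k_1$ so that, for $|k|\le k_1$ and all $V$ and $\theta$, replacing $L_0$ by $L_k$ changes this exponential by at most $1$ in norm. For $a=Ae^{i\theta}$ with $A$ large, Lemma~\ref{lem.block} gives
\[
\|S^{a,k}_{t,t+\tau/A}\|\le e^{\tau(m(t)\cos\theta+2\eta)} .
\]
We multiply these bounds over consecutive blocks, and use~\eqref{eq.crude} on the last, incomplete block. Since $m$ is Lipschitz, we obtain
\[
\log\|S^{a,k}_{0,T}\|\le\Re a\int_0^Tm\,dt+2\eta AT+C\tau T+C_0\tau .
\]
For $A$ large and $T\ge1$, the last two terms add up to at most $\eta AT$. Replacing $\eta$ by $\eta/3$ finishes the proof.
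\end{proof}

\section{Proof of Proposition~\ref{prop.lower}}

In this section $C$ denotes constants that depend only on $B$, $\beta$ and $m_0$. We need the following description of the spectrum at negative wavenumbers.

\begin{proposition}\label{prop.eigenvalue}
There is $\kappa_0\in(0,k_0]$ such that for all $\kappa\in(0,\kappa_0]$ and $V\in\V$, the operator $L_{-\kappa}(V)$ has a real, algebraically simple eigenvalue $c_*(V)>m(V)$. The rest of its spectrum lies in $\{\Re c<c_*(V)\}$. If $V(0)<m(V)$, then
\[
c_*(V)-m(V)\ge C^{-1}\kappa^{2/3}.
\]
\end{proposition}

The proof is given in Subsection~\ref{sub:eigenvalue}. We first make the spectral gap uniform over $\V$, and then follow the leading eigenvector in time.

\begin{corollary}\label{cor.gap}
Fix $\kappa\in(0,\kappa_0]$, and let $\Pi(V)$ be the spectral projection of $L_{-\kappa}(V)$ at $c_*(V)$. Then $c_*$ and $\Pi$ are continuous on $\V$. There are $\sigma>0$ and $M\ge1$, depending on $\kappa$, such that for all $V\in\V$ and $\tau\ge0$,
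\[
c_*(V)-m(V)\ge\sigma,\qquad\|\Pi(V)\|\le M,\qquad\big\|e^{-\tau c_*(V)}e^{\tau L_{-\kappa}(V)}-\Pi(V)\big\|\le Me^{-\sigma\tau}.
\]
\end{corollary}

\begin{proof}
Fix $V_0\in\V$. The eigenvalue $c_*(V_0)$ is isolated, so a vertical strip separates it from the rest of the spectrum. Enclose the two parts by contours on opposite sides of the strip. For $V$ near $V_0$, the same contours enclose the spectrum of $L_{-\kappa}(V)$. The Riesz projection of the right contour is continuous in $V$, and so has rank one. The eigenvalue inside that contour is the rightmost one, so it is $c_*(V)$. Integrating $e^{\tau c}(c-L_{-\kappa}(V))^{-1}$ over the left contour gives the last estimate near $V_0$. Compactness of $\V$ then gives uniform constants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.lower}]
By Proposition~\ref{prop.eigenvalue} and the third item of Lemma~\ref{lem.profile}, there are $b>0$ and $T_0\ge1$, independent of $\kappa$, such that
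\begin{equation}\label{eq.excess}
\int_0^T\big(c_*(U(t))-m(t)\big)\,dt\ge2b\kappa^{2/3}T\qquad\text{for }T\ge T_0 .
\end{equation}
Fix $\kappa$, and let $\eta:=b\kappa^{2/3}/3$ and $\ep:=1/(24M)$. Choose $\tau$ with $(M+3)e^{-\sigma\tau}\le\ep$ and $\log2\le\eta\tau$. Write $t_j:=j\tau/a$, $c_j:=c_*(U(t_j))$ and $\Pi_j:=\Pi(U(t_j))$. For $a$ large, Lemma~\ref{lem.block} and Corollary~\ref{cor.gap} give, for all $j$,
\[
e^{-\tau c_j}S^{a,-\kappa}_{t_j,t_{j+1}}=\Pi_j+Z_j,\qquad\|Z_j\|\le\ep,\qquad\|\Pi_{j+1}-\Pi_j\|\le\ep .
\]

Let $w_0$ be a unit vector in the range of $\Pi_0$, and let $w_{j+1}:=(\Pi_j+Z_j)w_j$. Suppose that $\|(I-\Pi_j)w_j\|\le\frac14\|w_j\|$, which is true for $j=0$. Then $\|w_{j+1}\|\ge(\frac34-\ep)\|w_j\|\ge\frac12\|w_j\|$. Also,
\[
\|(I-\Pi_{j+1})w_{j+1}\|=\|(\Pi_j-\Pi_{j+1})\Pi_jw_j+(I-\Pi_{j+1})Z_jw_j\|\le3M\ep\|w_j\|\le\tfrac14\|w_{j+1}\| .
\]
By induction, $\|w_n\|\ge2^{-n}$ for all $n$.

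Take $n=\lceil aT/\tau\rceil$. For $a$ large, $c_*(U(t))$ varies by at most $\eta$ on each block. Using~\eqref{eq.crude} on $[T,t_n]$, we obtain
\[
\log\|S^{a,-\kappa}_{0,T}\|\ge\sum_{j<n}\tau(c_j-\eta)-C_0\tau\ge a\int_0^Tc_*(U(t))\,dt-2\eta aT-(2\eta+C_0)\tau .
\]
For $a$ large we have $(2\eta+C_0)\tau\le\eta aT$. The proposition now follows from~\eqref{eq.excess}.
\end{proof}

\subsection{The leading eigenvalue: proof of Proposition~\ref{prop.eigenvalue}}\label{sub:eigenvalue}

Fix $V\in\V$ and a small $\kappa>0$. Write $m=m(V)$ and $L=L_{-\kappa}(V)$, and choose $y_0$ with $V(y_0)=m$. The set $Q:=\{y:V(y)>m_0/2\}$ has measure at most $C$. For $\Re c>m$, define
\[
p(y):=(c-V(y))^2,\qquad F(c):=\int_Q\frac{c^2}{(c-V)^2}\,dy .
\]
Since $|V'|\le B$, for $0<d<m_0/(2B)$ we have
\begin{equation}\label{eq.interval}
[y_0,y_0+d]\subseteq Q\qquad\text{and}\qquad d\le m+d-V\le(1+B)d\quad\text{on }[y_0,y_0+d].
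\end{equation}
The function $d\mapsto F(m+d)$ is strictly decreasing. It tends to infinity as $d\to0$ by~\eqref{eq.interval}, and it is at most $Cd^{-2}$ for $d\le1$. So for $\kappa$ small there is a unique $d_0$ with
\begin{equation}\label{eq.d0}
F(m+d_0)=2/\kappa,\qquad 0<d_0\le C\kappa^{1/2}.
\end{equation}
We work in the domain
\[
\D:=\{c:\Re c>m+d_0/2,\ |c|<C_0+2\}.
\]
For $c\in\D$ we have $|c-V|\ge\frac12(m+d_0-V)$, so~\eqref{eq.d0} gives $\int_Q|p|^{-1}\le C/\kappa$. Outside $Q$ we have $|c-V|\ge m_0/2$. Therefore, for $c\in\D$,
\begin{equation}\label{eq.p-bounds}
|p|\le C,\qquad|p-c^2|+|p'|\le Ce^{-\beta y},\qquad\int_y^\infty\frac{e^{-\beta z}}{|p(z)|}\,dz\le\frac C\kappa e^{-\beta y}.
\end{equation}
The next lemma gives the dispersion relation, with an error that is uniform over $\V$.

\begin{lemma}\label{lem.dispersion}
For $\kappa$ small there is a holomorphic function $F_1$ on $\D$, real on the real axis, with $|F_1|\le C$ and the following property. A point $c\in\D$ is an eigenvalue of $L$ if and only if
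\[
F(c)+F_1(c)=1/\kappa .
\]
A simple root of this equation is an algebraically simple eigenvalue.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the space of continuous functions on $[0,\infty)$ with finite norm $\sup_y e^{\beta y}|g(y)|$. Define $N=N_1+N_2$ on $\mathcal G$ by
\[
N_1g(y):=\kappa\int_y^\infty g,\qquad N_2g(y):=\kappa p(y)\int_y^\infty\frac gp .
\]
By~\eqref{eq.p-bounds}, $\|N_1\|\le C\kappa$ and $\|N_2\|\le C$. Moreover $N_2^2g(y)=\kappa^2p(y)\int_y^\infty\big(\int_z^\infty g/p\big)\,dz$, so $\|N_2^2\|\le C\kappa$. Hence $\|N^2\|\le C\kappa$, and $\|(I-N)^{-1}\|\le C$ for $\kappa$ small. Define $g_c\in\mathcal G$ and $\chi_c$ by
\begin{equation}\label{eq.volterra}
g_c=\kappa(c^2-p)+Ng_c,\qquad\chi_c(y):=1-\int_y^\infty\frac{g_c}p .
\end{equation}
These are holomorphic in $c$ and real for real $c$, and $\|g_c\|_{\mathcal G}\le C\kappa$. Substituting the first equation into the second,
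\[
\chi_c(0)=1-\kappa\int_0^\infty\Big(\frac{c^2}p-1\Big)dy-\kappa\int_0^\infty\frac1{p(y)}\Big(\int_y^\infty g_c\Big)dy-\kappa\int_0^\infty\Big(\int_y^\infty\frac{g_c}p\Big)dy .
\]
By~\eqref{eq.p-bounds} and the lower bound for $|p|$ outside $Q$, the first integral is $F(c)+O(1)$ and the other two are $O(1)$. Thus
\[
\chi_c(0)=1-\kappa\big(F(c)+F_1(c)\big),
\]
where $F_1$ is holomorphic, real on the real axis, and bounded by $C$.

We now relate $\chi_c$ to $L$. Let $\mathcal Y$ be the space of $\psi\in H^1_{\mathrm{loc}}([0,\infty))$ for which $e^{-\kappa y}\psi$ is bounded. For $\psi\in\mathcal Y$, put
\[
\mathcal R_c\psi:=(V-c)(\psi'-\kappa\psi)-V'\psi-2\kappa\int_y^\infty e^{\kappa(z-y)}V'\psi\,dz .
\]
If $w\in L^2$, then $J_{-\kappa}w\in\mathcal Y$ and $(L-c)w=\mathcal R_cJ_{-\kappa}w$. Write $\psi=(V-c)e^{\kappa y}\chi$, so that $\chi$ is bounded. A direct computation shows that $\mathcal R_c\psi=0$ is equivalent to
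\begin{equation}\label{eq.chi}
p\chi'=\kappa\int_y^\infty e^{2\kappa(z-y)}p'\chi\,dz .
\end{equation}
Set $g:=p\chi'$. Since $2\kappa<\beta$, equation~\eqref{eq.chi} holds if and only if $g\in\mathcal G$ and
\[
g'=-\kappa p'\chi-2\kappa g=-\kappa(p\chi)'-\kappa g .
\]
When $g\in\mathcal G$, the function $\chi$ has a limit $\ell$ at infinity, and $\chi=\ell-\int_y^\infty g/p$. Integrating from $y$ to infinity shows that the last display is equivalent to
\[
g=\kappa(c^2\ell-p\chi)+\kappa\int_y^\infty g=\ell\kappa(c^2-p)+Ng .
\]
Comparing with~\eqref{eq.volterra}, we see that the kernel of $\mathcal R_c$ in $\mathcal Y$ is spanned by $\psi_c:=(V-c)e^{\kappa y}\chi_c$. The function
\[
w_c:=\psi_c'-\kappa\psi_c=e^{\kappa y}\big(V'\chi_c+(V-c)\chi_c'\big)
\]
decays exponentially, and $\psi_c=J_{-\kappa}w_c$ exactly when $\psi_c(0)=0$. So $c$ is an eigenvalue if and only if $\chi_c(0)=0$, and then $w_c$ spans the eigenspace.

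Finally, suppose that $c$ is an eigenvalue and $(L-c)w=w_c$ for some $w\in L^2$. Differentiating $\mathcal R_c\psi_c=0$ in $c$ gives $\mathcal R_c\partial_c\psi_c=w_c$. Thus $J_{-\kappa}w-\partial_c\psi_c$ lies in the kernel of $\mathcal R_c$. It is then a multiple of $\psi_c$, and vanishes at $y=0$. This forces $\partial_c\chi_c(0)=0$, so $c$ is a multiple root.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.eigenvalue}]
Let $G:=F+F_1$. Consider $x=m+d$ with $d_0\le d\le d_1$, where $d_1<\min(1,m_0/(2B))$ will be chosen below. The disc of radius $d/2$ about $x$ lies in $\D$, and $\partial_cF_1(x)$ is real. So Cauchy's estimates and the bound $|F_1|\le C$ give, for real $s$ with $x+is\in\D$,
\[
|\partial_cF_1(x)|\le\frac Cd,\qquad|\Re F_1(x+is)-F_1(x)|\le C\min\Big(1,\frac{s^2}{d^2}\Big).
\]
The corresponding quantities for $F$ are larger by a factor $1/d$. Indeed, both integrands below are nonnegative on $Q$, and restricting them to the interval in~\eqref{eq.interval} gives
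\[
-\partial_cF(x)=\int_Q\frac{2xV}{(x-V)^3}\,dy\ge\frac1{Cd^2}
\]
and
\begin{align*}
F(x)-|F(x+is)|&\ge\int_Q\Big(\frac{x^2}{(x-V)^2}-\frac{x^2+s^2}{(x-V)^2+s^2}\Big)dy\\
&=\int_Q\frac{s^2\,V(2x-V)}{(x-V)^2\big((x-V)^2+s^2\big)}\,dy\ge\frac1{Cd}\min\Big(1,\frac{s^2}{d^2}\Big).
\end{align*}
We can therefore fix $d_1$, depending only on $B$, $\beta$ and $m_0$, so that
\begin{equation}\label{eq.dominance}
\partial_cG(x)<0\quad\text{and}\quad\Re G(x+is)<G(x)\qquad\text{for }x\in[m+d_0,m+d_1],\ s\ne0,\ x+is\in\D .
\end{equation}

Now take $\kappa_0$ small. Then $d_0<d_1$ and $G(m+d_0)\ge2/\kappa-C>1/\kappa$. Also $|G|\le C<1/\kappa$ on $\D\cap\{\Re c\ge m+d_1\}$. By~\eqref{eq.dominance}, the equation $G=1/\kappa$ has a simple root $c_*\in(m+d_0,m+d_1)$, and no other root in $\D\cap\{\Re c\ge c_*\}$. Since $\|L\|\le C_0$, every point of the spectrum with $\Re c\ge c_*$ is an eigenvalue in $\D$. Lemma~\ref{lem.dispersion} now gives all the assertions except the last.

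If $V(0)<m$, then $y_0>0$ and $V'(y_0)=0$. Since $V'$ is $B$-Lipschitz, $V\ge m-Bd_0/2$ on $[y_0,y_0+\sqrt{d_0}]$. In particular this interval lies in $Q$. Hence
\[
2/\kappa=F(m+d_0)\ge C^{-1}d_0^{-3/2},
\]
and so $c_*-m\ge d_0\ge C^{-1}\kappa^{2/3}$.
\end{proof}

\section{Proof of Theorem~\ref{thm.pipe}}

At high frequency the Stokes layer is thin, so it sees neither the curvature of the pipe nor the mean shear. We show by compactness that the unstable multiplier of the flat layer persists.

Fix $R$, and take $\xi$ and $\lambda$ from Theorem~\ref{thm.main} with $f=\cos t$. Let $M:=\sol^{R,\xi}_{0,2\pi}$, which has the isolated eigenvalue $\mu_0:=e^{2\pi\lambda}$. Consider any sequence of parameters $\Omega_j\to\infty$, $\nu_j\in(0,1]$, $u_{0,j}\in[0,1]$. Measure time in units of $1/\Omega_j$ and length in units of $\sqrt{\nu_j/\Omega_j}$. The viscosity becomes $1$, and the radius of the pipe becomes $H_j:=\sqrt{\Omega_j/\nu_j}\to\infty$. With $y$ the distance to the wall, the flow~\eqref{eq.womersley} becomes $W_j-R\cos t$, where
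\[
W_j(t,y):=R\Re\bigg[e^{it}\frac{I_0(\sqrt i\,(H_j-y))}{I_0(\sqrt i\,H_j)}\bigg]+\frac{u_{0,j}}{\Omega_j}\Big(2y-\frac{y^2}{H_j}\Big).
\]
Along the ray $\arg z=\pi/4$, both $I_0(z)$ and its derivative are asymptotic to $e^z/\sqrt{2\pi z}$. Hence $W_j\to RU$ and $W_j'\to RU'$ locally uniformly. Using $H_j\le(1+y)(1+H_j-y)$, we also get for large $j$
\begin{equation}\label{eq.pipe-shear}
|W_j'|\le CRe^{-y/2}+2/\Omega_j\qquad\text{on }[0,H_j].
\end{equation}

Choose integers $n_j$ with $n_j/H_j\to\xi_3$. We consider perturbations $v(t,y)e^{i(\xi_1x_1+n_j\vartheta)}$, where $\vartheta$ is the polar angle and $v_1,v_2,v_3$ are the axial, inward and azimuthal components. Let $X_j$ be the space of such fields with $\|v\|_j^2:=\int_0^{H_j}|v|^2(1-y/H_j)\,dy$ finite that are divergence-free and tangent to the wall. They satisfy
\begin{equation}\label{eq.pipe-div}
i\xi_1v_1+v_2'+\frac{in_jv_3-v_2}{H_j-y}=0,\qquad v_2(0)=0 .
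\end{equation}
The term $-R\cos t$ only multiplies solutions by the periodic factor $e^{i\xi_1R\sin t}$, so we drop it. Let $M_j$ be the solution operator on $X_j$, from time $0$ to time $2\pi$, of the equations linearized at $W_j\mathrm e_1$. It is compact, since the cross-section is bounded. Solutions obey
\begin{equation}\label{eq.pipe-energy}
\frac12\frac d{dt}\|v\|_j^2+\|\nabla v\|_j^2\le\int_0^{H_j}|W_j'||v_1||v_2|\,(1-y/H_j)\,dy .
\end{equation}

For $h_j\in X_j$, we write $h_j\rightharpoonup h$ if $\|h_j\|_j$ is bounded and $h_j\to h$ weakly in $L^2(0,Y)$ for every $Y$. Every bounded sequence has a subsequence that converges in this sense. By~\eqref{eq.pipe-div}, the second components then converge locally uniformly, and $h\in X_\xi$.

\begin{lemma}\label{lem.pipe}
If $h_j\rightharpoonup h$, then $M_jh_j\rightharpoonup Mh$. If moreover $h=0$, then
\[
\limsup_{j}\|M_jh_j\|_j\le\limsup_j\|h_j\|_j .
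\]
Every $\phi\in X_\xi\cap C_c^\infty((0,\infty))$ is the limit, in this sense, of a sequence $\phi_j\in X_j$.
\end{lemma}

\begin{proof}
Since $\xi_1\ne0$, the divergence condition determines the first component from the other two. It follows that the fields $\phi$ in the statement are dense in $X_\xi$ and in $X_\xi\cap H^1_0$. Given such a $\phi$, define $\phi_j$ by keeping its last two components and solving~\eqref{eq.pipe-div} for the first. Then $\phi_j\to\phi$ in $C^\infty$, with supports in a fixed compact set.

Let $v^j$ be the solution with data $h_j$. By~\eqref{eq.pipe-shear} and~\eqref{eq.pipe-energy}, both $\sup_{t\le2\pi}\|v^j\|_j$ and $\int_0^{2\pi}\|\partial_yv^j\|_j^2\,dt$ are bounded. So every weak limit $v$ of $v^j$ in space and time lies in $L^\infty_tX_\xi\cap L^2_tH^1_0$. We have
\[
\langle v^j(t),\phi_j\rangle_j=\langle h_j,\phi_j\rangle_j+\int_0^t\Big(\langle v^j,\Delta\phi_j\rangle_j-\langle i\xi_1W_jv^j+W_j'v^j_2\mathrm e_1,\phi_j\rangle_j\Big)ds,
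\]
and $\Delta\phi_j\to(\partial_y^2-|\xi|^2)\phi$ uniformly. Passing to the limit shows that $v$ is the unique weak solution of~\eqref{eq.lns} with data $h$. The same identity then gives $v^j(t)\rightharpoonup v(t)$ for each $t$.

If $h=0$, then $v^j_2(t)\to0$ locally uniformly for each $t$. By~\eqref{eq.pipe-shear}, the right side of~\eqref{eq.pipe-energy} is bounded and tends to zero for each $t$. Integrating in time proves the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.pipe}]
Choose a closed disc $\mathcal B\subseteq\{|\mu|>|\mu_0|^{1/2}\}$, centered at $\mu_0$, whose boundary misses the spectrum of $M$. An eigenvalue of $M_j$ in $\mathcal B$ gives a Floquet solution with growth rate at least $\frac12\Omega_j\Re\lambda$ in the original units. So if the theorem fails, there is a sequence of parameters as above for which no $M_j$ has spectrum in $\mathcal B$.

We claim that $(M_j-\mu)^{-1}$ is bounded uniformly in $j$ and $\mu\in\partial\mathcal B$. Otherwise, along a subsequence, there are unit vectors $h_j\rightharpoonup h$ and points $\mu_j\to\mu\in\partial\mathcal B$ with $\|M_jh_j-\mu_jh_j\|_j\to0$. Lemma~\ref{lem.pipe} gives $Mh=\mu h$, so $h=0$. The same lemma then gives $|\mu|=\lim\|M_jh_j\|_j\le1$. This is false, and the claim follows.

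By the maximum principle, $(M_j-\mu_0)^{-1}$ is also bounded uniformly in $j$. Take $\phi$ and $\phi_j$ as in Lemma~\ref{lem.pipe}. Along a subsequence $(M_j-\mu_0)^{-1}\phi_j\rightharpoonup h$, and the lemma gives $(M-\mu_0)h=\phi$. Thus $M-\mu_0$ has dense range. But by Proposition~\ref{prop.reduction} it is a Fredholm operator of index zero, and its kernel is nontrivial. This is a contradiction.
\end{proof}

\end{document}
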